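\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{remark}
\newtheorem*{remark*}{{\bf Remark}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\norm}[1]{\lVert #1\rVert}
\numberwithin{equation}{section}

\title{The digits of polynomial and Hardy field sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the sum of digits, and automatic sequences in general, along sequences of polynomial growth. For every base and every integer polynomial $P$ of degree at least two, we find the distribution of the sum of digits of $P(n)$ in residue classes, with a power saving error term. This solves the third problem of Gelfond. We also treat $\floor{n^c}$ for all non-integers $c>1$, and we show that the Thue--Morse sequence is normal along each of these sequences. The results follow from the fact that a Gowers uniform automatic sequence has no bias along them.
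\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $s_q(n)$ be the sum of the digits of $n$ in base $q\geq2$. The study of the averages
\[
\frac1N\sum_{n=1}^N e\big(\alpha\, s_q(\floor{a(n)})\big)
\]
goes back to Gelfond \cite{Gelfond}, who treated linear $a$ and ended his paper with three problems. The third of them asks for the distribution of $s_q(P(n))$ in residue classes, where $P$ is a polynomial. A parallel question, studied by Mauduit and Rivat \cite{MR05}, concerns $\floor{n^c}$. We answer both, with no restriction on the base, the degree or the exponent. Our starting point is the method by which Tsinas \cite{Tsinas} obtained seminorm estimates for ergodic averages along Hardy field sequences.

\subsection{Statement of the problem and main results}

Since $s_q(n)\equiv n \pmod{q-1}$, the values $s_q(P(n))$ are subject to a congruence condition. Our first theorem says that there is no other obstruction.

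\begin{theorem}\label{gelfond}
Let $q,m\geq2$, let $g=\gcd(m,q-1)$, and let $P$ be a polynomial of degree at least $2$ that maps $\N$ into $\N\cup\{0\}$. There is $\sigma>0$ such that, for every integer $b$,
\[
\#\{n\leq N: s_q(P(n))\equiv b\bmod m\}=\frac gm\,\#\{n\leq N: P(n)\equiv b\bmod g\}+O(N^{1-\sigma}).
\]
\end{theorem}

Mauduit and Rivat \cite{MR09} proved this for $P(n)=n^2$. Drmota, Mauduit and Rivat \cite{DMR11} handled general degrees when $q$ is a prime that is large in terms of the degree and does not divide the leading coefficient. Spiegelhofer \cite{Scubes} proved equidistribution for $P(n)=n^3$ and $q=m=2$. Lower bounds for general $P$ are due to Dartyge and Tenenbaum \cite{DT}. As far as we know, the case $q=m=2$ was open for every polynomial of degree at least $4$.

We can also count blocks of consecutive values, for the following class of functions.

\begin{definition}\label{admissible}
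A non-negative function $a$ is admissible, with exponent $c>1$, if it has one of the following forms.
\begin{itemize}
\item[(P)] It is a polynomial of degree $c$ that takes integer values on $\N$.
\item[(R)] It is smooth and $|a^{(k)}(t)|=t^{c-k+o(1)}$ as $t\to\infty$, for every $k\geq0$.
\end{itemize}
\end{definition}

Examples of type (R) are $t^c$ for non-integer $c>1$, $t^2\log t$ and $t^\pi+t^2$. Lemma \ref{hardy} shows that (R) holds for all positive, strongly non-polynomial Hardy field functions that grow faster than $t^{1+\e}$ for some $\e>0$.

\begin{theorem}\label{normal}
Let $a$ be admissible, let $q,m\geq2$ satisfy $\gcd(m,q-1)=1$, and let $L\geq0$. There is $\sigma>0$ such that, for all integers $b_0,\dots,b_L$,
\[
\#\{n\leq N: s_q(\floor{a(n+i)})\equiv b_i\bmod m\ \text{ for }0\leq i\leq L\}=\frac N{m^{L+1}}+O(N^{1-\sigma}).
\]
In particular, the Thue--Morse sequence $s_2(n)\bmod 2$ is normal along $\floor{a(n)}$.
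\end{theorem}

For $a(t)=t^c$ and $L=0$, equidistribution was known for $c<7/5$ \cite{MR05}, for bases that are large in terms of $c$ \cite{Morg}, and, in the Thue--Morse case, for $c<2$ \cite{Slevel}. Normality of the Thue--Morse sequence was known along $\floor{n^c}$ for $1<c<3/2$ \cite{MS} and along the squares \cite{DMR19}. It was expected to hold for all non-integer $c>1$ and for polynomials of higher degree (see \cite{MS,DMR19}), and Theorem \ref{normal} confirms this.

\subsection{Gowers uniformity and automatic sequences}

Both theorems are special cases of the following one, which is our main result. The terms in it are defined in Section \ref{background}.

\begin{theorem}\label{main}
Let $a$ be admissible and let $f_0,\dots,f_L$ be complex valued $q$-automatic sequences, at least one of which is highly Gowers uniform. Then there is $\sigma>0$ such that
\[
\frac1N\sum_{n=1}^N f_0(\floor{a(n)})\,f_1(\floor{a(n+1)})\cdots f_L(\floor{a(n+L)})\ll N^{-\sigma}.
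\]
\end{theorem}

For instance, the Rudin--Shapiro sequence is highly Gowers uniform \cite{Kon}, so it too is normal along $\floor{a(n)}$. Combining Theorem \ref{main} with the structure theorem of \cite{BKM}, we obtain a statement about all automatic sequences.

\begin{corollary}\label{automatic}
Let $f$ be a complex valued automatic sequence.

i) If $c>1$ is not an integer, then
\[
\frac1N\sum_{n\leq N}f(\floor{n^c})=\frac1{cN}\sum_{n\leq N^c}n^{1/c-1}f(n)+o(1).
\]
Consequently, every symbol has the same logarithmic density in $(f(\floor{n^c}))$ as in $(f(n))$. It has a natural density in one of these sequences if and only if it has one in the other.

ii) If $P$ is as in Theorem \ref{gelfond}, then every symbol has a logarithmic density in $(f(P(n)))$.
\end{corollary}

Deshouillers, Drmota and Morgenbesser \cite{DDM} proved the statement on densities in i) for $c<7/5$. For synchronizing automata it was known for all $c$ \cite{DDMSS}. Part ii) was known for the squares \cite{ADM}.

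\subsection{General overview of the proof and organization of the paper}

In \cite{Tsinas}, which develops an idea of Frantzikinakis \cite{Fra}, a long average is written as an average of short ones, and on each short interval the iterates are replaced by Taylor polynomials. A change of variables adapted to the leading coefficients, together with an induction on polynomial families, then gives a bound that is uniform over the variable polynomials. Averaging this bound over the base point produces a uniformity seminorm. We follow the same plan. Here there is no invariant measure to integrate against, and the role of the different functions in a multiple ergodic average is played by different blocks of digits of one number.

When the Taylor polynomial is linear, the blocks can be eliminated one at a time with the Cauchy--Schwarz inequality, until a Gowers norm remains. This is Spiegelhofer's method in \cite{Slevel}, and we use a version of it at the end of our argument. Linear approximation is unavailable when $c\geq2$. The new ingredient is Proposition \ref{separation}, which passes to a multidimensional progression on which \emph{each block of digits of the polynomial depends linearly on a variable of its own}. Its proof is an induction in the spirit of Bergelson's PET scheme \cite{Ber}.

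Section \ref{background} contains background and derives the other results from Theorem \ref{main}. Section \ref{reduction} reduces that theorem to an estimate for products of functions of single digits. The induction is in Section \ref{polynomials}, and the estimate is proved in Section \ref{final}. Two routine facts about admissible functions are left to the appendix.

\subsection{Some open problems}

Our exponent $\sigma$ decreases extremely fast with $c$, because the induction is long. We also make no claim about prime arguments.

\begin{problem}
For fixed $q$ and $m$, does Theorem \ref{gelfond} hold with $1/\sigma$ bounded by a polynomial in the degree of $P$?
\end{problem}

\begin{problem}
Does Theorem \ref{main} hold when $n$ ranges over the primes?
\end{problem}

\subsection*{Notational conventions}
We write $[T]=\{1,\dots,T\}$, $\T=\R/\Z$ and $e(x)=e^{2\pi ix}$. The distance from $x$ to the nearest integer is $\norm x$. The symbol $\E$ denotes both averages and expectations, and $\mathcal C$ is complex conjugation. A function is $1$-bounded if its modulus is at most $1$. Distances between probability distributions are measured in $\ell^1$.

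Throughout, $N$ is a sufficiently large integer. A real random variable $\xi$ is \emph{$\delta$-equidistributed} if $|\E\, e(n\xi)|\leq N^{-\delta}$ for all integers $1\leq n\leq N^\delta$. By the Erd\H os--Tur\'an inequality, it then satisfies
\begin{equation}\label{ET}
\mathbb P(\xi\bmod1\in I)=|I|+O(N^{-\delta}\log N)\qquad\text{for every arc }I\subseteq\T.
\end{equation}

\section{Background material}\label{background}

\subsection{Gowers norms}

For a bounded function $F$ on a compact abelian group $Z$ with its Haar probability measure, put
\[
\norm F_{U^k(Z)}^{2^k}=\int_{Z^{k+1}}\prod_{\underline\e\in\{0,1\}^k}\mathcal C^{|\underline\e|}F(x+\e_1h_1+\dots+\e_kh_k)\,dx\,dh.
\]
For finitely supported functions on $\Z$ we use the same formula with counting measure, and we set $\norm f_{U^k[N]}=\norm{f1_{[0,N)}}_{U^k(\Z)}/\norm{1_{[0,N)}}_{U^k(\Z)}$. Following \cite{BKM}, we call $f$ \emph{highly Gowers uniform} if for each $k\geq2$ there is $\eta_k>0$ with $\norm f_{U^k[N]}\ll_k N^{-\eta_k}$.

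We need three standard consequences of the Cauchy--Schwarz inequality (see \cite{Tao}). First, let $z_1,\dots,z_k$ be independent random variables, and let $b_\iota$ be a $1$-bounded function of them that does not depend on $z_\iota$. Then
\begin{equation}\label{box}
\Big|\E\, G(z_1,\dots,z_k)\prod_{\iota=1}^kb_\iota\Big|^{2^k}\leq\E\prod_{\underline\e\in\{0,1\}^k}\mathcal C^{|\underline\e|}G(z_1^{\e_1},\dots,z_k^{\e_k}),
\end{equation}
where $z_\iota^0,z_\iota^1$ are independent copies of $z_\iota$.

Second, let $F_0,\dots,F_L$ be $1$-bounded functions on $\T$ and let $G_\theta(x)=\prod_{i=0}^LF_i(x+i\theta)$. Then
\begin{equation}\label{vN}
\int_\T\norm{G_\theta}_{U^k(\T)}^{2^k}\,d\theta\leq\min_i\norm{F_i}_{U^{k+L+1}(\T)}^{2^k}.
\end{equation}
To see this, expand the left side, apply the generalized von Neumann inequality for progressions $x,x+\theta,\dots,x+L\theta$ to the $k$-fold multiplicative derivatives of the $F_i$, and use H\"older's inequality.

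Third, if $\phi$ is a function on $\Z/B\Z$ and $F(x)=\phi(\floor{Bx})$, then
\begin{equation}\label{step}
\norm F_{U^k(\T)}\leq\norm\phi_{U^k(\Z/B\Z)}.
\end{equation}
Indeed, once the fractional parts of $Bx,Bh_1,\dots,Bh_k$ are fixed, the integral defining the left side is a Gowers inner product of translates of $\phi$.

\subsection{Automatic sequences}

A sequence $f$ is \emph{$q$-automatic} if $f(n)$ is the output of a finite automaton that reads the base $q$ expansion of $n$. For a word $x$ of digits, possibly empty or with leading zeros, let $f[x]$ be the value of $f$ at the integer represented by $x$. If $f$ is $q$-automatic, the matrix $(f[xy])_{x,y}$ has finitely many distinct rows. An automaton is \emph{synchronizing} if some word takes all of its states to the same state. We use the main result of Byszewski, Konieczny and M\"ullner in the following form.

\begin{theoremA}[\cite{BKM}]
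Every complex valued $q$-automatic sequence is a sum $f_{\rm str}+f_{\rm uni}$, where $f_{\rm uni}$ is highly Gowers uniform and $f_{\rm str}(n)$ is a function of the following data: the residue of $n$ modulo a fixed integer $M$, and the outputs of two synchronizing automata that read $n$ in base $q_1$, one from each end. Here $q_1$ is a power of $q$.
\end{theoremA}

Both summands are then $q$-automatic. For $k\in\N$, let $E_k$ be the set of $n$ for which the $k$ lowest or the $k$ leading digits in base $q_1$ fail to contain the synchronizing word of the automaton that reads those digits last. Put $f_{{\rm str},k}=f_{\rm str}(1-1_{E_k})$. For large $n$, both $1_{E_k}(n)$ and $f_{{\rm str},k}(n)$ depend only on $n\bmod Mq_1^k$ and on the $k$ leading digits of $n$. The upper density of $E_k$ tends to $0$ as $k\to\infty$.

\begin{proof}[Proof that Theorem \ref{main} implies Theorems \ref{gelfond} and \ref{normal}]
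Let $\alpha$ be rational with $(q-1)\alpha\notin\Z$. The sequence $f(n)=e(\alpha s_q(n))$ is $q$-automatic, and we recall why it is highly Gowers uniform. We have
\[
\sum_{n<q^k}f(n)e(\theta n)=\prod_{i<k}\ \sum_{0\leq b<q}e\big(b(\alpha+q^i\theta)\big).
\]
Since $q(\alpha+q^i\theta)-(\alpha+q^{i+1}\theta)=(q-1)\alpha$, one of any two consecutive factors has modulus bounded away from $q$. Thus $f$ has mean zero on every residue class, and so does $f_{\rm str}=f-f_{\rm uni}$. It follows that $f_{\rm str}\overline{f_{{\rm str},k}}$ has mean zero for each $k$, and hence so does $|f_{\rm str}|^2$. The support of $f_{\rm str}$ is therefore an automatic set of density zero. Such a set has $O(N^{1-\e})$ elements below $N$ for some $\e>0$ \cite{Cob}. So $f_{\rm str}$, and with it $f$, is highly Gowers uniform.

Now detect the congruences in the two theorems with additive characters modulo $m$. Theorem \ref{main} bounds every term that involves some $\alpha=j/m$ with $(q-1)\alpha\notin\Z$. The other values of $\alpha$ are the multiples of $1/\gcd(m,q-1)$. For them $e(\alpha s_q(n))=e(\alpha n)$, and they give the main terms.
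\end{proof}

\begin{proof}[Proof that Theorem \ref{main} implies Corollary \ref{automatic}]
The contribution of $f_{\rm uni}$ is negligible, by Theorem \ref{main} and partial summation. The $k$ leading digits of $\floor{n^c}$ are constant on intervals of the form $[x,\lambda x)$, where $\lambda$ takes finitely many values greater than $1$. On these intervals $\floor{n^c}$ is asymptotically equidistributed modulo $Mq_1^k$. This proves the formula in i) for $f_{{\rm str},k}$ and for $1_{E_k}$. Letting $k\to\infty$ proves it for $f_{\rm str}$. The assertions on densities follow by partial summation, since automatic sequences have logarithmic densities \cite{Cob}.

For ii), note that $P(n)\bmod Mq_1^k$ is periodic and that $\log P(n)=c\log n+\text{const}+o(1)$. So $f_{{\rm str},k}(P(n))$ has a logarithmic mean. The $q_1$-adic integers whose expansion omits a given word form a closed null set. The limiting distribution of $P(n)$ in the $q_1$-adic integers is absolutely continuous, because $P'$ has finitely many zeros in each $\Z_p$. Hence the logarithmic density of $\{n:P(n)\in E_k\}$ tends to $0$, and we can let $k\to\infty$ again.
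\end{proof}

\subsection{Polynomial phases}

We use Weyl's inequality in the following form \cite[Proposition 4.3]{GT}.

\begin{lemma}\label{weyl}
For every $d$ there is $C_d\geq1$ with the following property. If $0<\e\leq1/2$ and $|\E_{t\in[T]}e(\beta_0+\beta_1t+\dots+\beta_dt^d)|\geq\e$, then some integer $1\leq u\leq\e^{-C_d}$ satisfies $\norm{u\beta_j}\leq\e^{-C_d}T^{-j}$ for $1\leq j\leq d$.
\end{lemma}

The next lemma is a classical consequence.

\begin{lemma}\label{recurrence}
For all $R,d$ there is $A=A(R,d)\geq1$ with the following property. If $\alpha_1,\dots,\alpha_R\in\T$, $1\leq k\leq d$ and $0<\kappa\leq1/2$, then some integer $1\leq Q\leq\kappa^{-A}$ satisfies $\norm{Q^k\alpha_\rho}\leq\kappa$ for all $\rho$.
\end{lemma}

\begin{proof}
Let $R=1$ and suppose that no $Q\leq T=\floor{\kappa^{-A}}$ works. The Erd\H os--Tur\'an inequality gives $1\leq n\ll1/\kappa$ with $|\E_{t\in[T]}e(n\alpha_1t^k)|\gg\kappa^2$. By Lemma \ref{weyl}, some $u\leq\kappa^{-O(1)}$ satisfies $\norm{u\alpha_1}\leq\kappa^{-O(1)}/T$. If $A$ is large, $Q=u$ works after all.

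For general $R$, let $A'=A(R-1,d)$. Choose $Q_1$ with $\norm{Q_1^k\alpha_R}\leq\kappa^{1+dA'}$. Then choose $Q_2\leq\kappa^{-A'}$ for the numbers $Q_1^k\alpha_\rho$ with $\rho<R$, and take $Q=Q_1Q_2$.
\end{proof}

\section{Reduction to products over digits}\label{reduction}

We shall work in a base $B$ that is a small power of $N$, so that $a(n)$ has a bounded number of digits. The $j$-th digit of $x$ is $\floor{x/B^j}\bmod B$.

\begin{proposition}\label{digits}
Let $a$ be admissible with exponent $c$, and let $L\geq0$ and $q\geq2$. There is $\omega>0$ for which the following holds. For each $N$, let $B$ be an integer with $N^\omega/q<B\leq N^\omega$, and let $J$ be the least integer with $B^J\geq N^{c-1/2}$. For $0\leq i\leq L$ and $0\leq j<J$, let $\Phi_i$ and $\phi_{i,j}$ be $1$-bounded functions on $\Z$ and on $\Z/B\Z$ respectively, which may depend on $N$. Assume that there is $i_0$ such that, for every $k\geq2$ and some $\eta_k>0$,
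\begin{equation}\label{uniform}
\max_j\norm{\phi_{i_0,j}}_{U^k(\Z/B\Z)}\ll_kB^{-\eta_k}.
\end{equation}
Then, for some $\sigma>0$,
\begin{equation}\label{goal}
S:=\underset{N<n\leq2N}\E\ \prod_{i=0}^L\Big(\Phi_i\big(\floor{a(n+i)/B^J}\big)\prod_{j=0}^{J-1}\phi_{i,j}\big(\floor{a(n+i)/B^j}\big)\Big)\ll N^{-\sigma}.
\end{equation}
\end{proposition}

\begin{proof}[Proof that Proposition \ref{digits} implies Theorem \ref{main}]
We may assume that the $f_i$ are $1$-bounded, and by dyadic decomposition we may average over $N<n\leq2N$. Take $B$ to be a power of $q$.

If $f$ is $q$-automatic, the matrix $(f[xy])$ has finite rank. Choosing a maximal invertible submatrix, we find finitely many words $u_\mu,v_\nu$ and constants $c_{\mu\nu}$ such that
\[
f[xy]=\sum_{\mu,\nu}c_{\mu\nu}\,f[xv_\nu]\,f[u_\mu y]\qquad\text{for all words }x,y.
\]
Write the expansion of an integer as $x_Jx_{J-1}\cdots x_0$, where $x_0,\dots,x_{J-1}$ have length $\log_qB$. Applying the identity $J=O(1)$ times expresses $f[x_J\cdots x_0]$ as a linear combination of $O(1)$ products $\prod_jf[u_j'x_jv_j']$. The coefficients are $O(1)$, and the words $u_j',v_j'$ come from a fixed finite set. So our average is a bounded combination of averages of the form \eqref{goal}.

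It remains to check \eqref{uniform} for $\phi(x)=f[u'xv']$ when $f$ is highly Gowers uniform. The values of $\phi$ are those of $f$ along a progression of length $B$ in an interval $[0,O(B))$. Split $[0,B)$ into three intervals $I$ of length at most $B/2$. A cube in $\Z/B\Z$ with all its vertices in $I$ lifts to a cube in $\Z$, so
\[
\norm{\phi1_I}_{U^k(\Z/B\Z)}^{2^k}=B^{-k-1}\norm{f1_{I'}}_{U^k(\Z)}^{2^k}
\]
for a progression $I'\subseteq[0,O(B))$. On this last interval, $1_{I'}$ is a combination of linear phases whose coefficients have total modulus $O(\log B)$. Multiplication by a linear phase preserves the $U^k$ norm, and \eqref{uniform} follows.
\end{proof}

\subsection{An example}

We describe the induction of the next section informally for $p(h)=\alpha h^2$, where $\alpha$ is a large power of $N$ and $h$ is at most a small power of $N$.

Cut the digits into $K$ short blocks. By Lemma \ref{recurrence}, there is a small integer $Q_l$ such that adding $\alpha Q_l^2$ has almost no effect on the $l$-th block. Substitute $h=Q_1z_1+\dots+Q_Kz_K$. As far as the $l$-th block is concerned, $p$ is now linear in $z_l$, but its slope involves the other variables.

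An integer that removes all $K-1$ coefficients $2\alpha Q_1Q_l$ from the whole first block would be too large. So we cut that block into far shorter pieces. For each piece, a very small integer removes all of these coefficients, and we replace $z_1$ by the corresponding combination of new variables. This greatly increases the number of coefficients to be removed from the second block, so we cut that block into still shorter pieces. The integers needed for those are too small to disturb the first block. After $K$ rounds, every piece has a variable on which it essentially does not depend.

Two more things must be arranged. The progressions that arise have to cover the original interval evenly, and their steps have to be generic enough to move one chosen digit freely. We achieve the first with random translations and the second with random dilations.

\section{Separating the digits of variable polynomials}\label{polynomials}

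In this section we fix $d\geq1$, $L\geq0$, $c>0$ and $0<\eta<1$, and we put $H=\floor{N^\eta}$. Let $B\geq2$ and $J$ be integers with $B^J\leq N^c$. Let $r$ be a random variable with finitely many values, and let $p_0,\dots,p_L$ be real polynomials of degree at most $d$ that depend on $r$. No constant in this section depends on $B$, $J$, $r$ or the polynomials.

\subsection{Invisible numbers and frames}

A real number $\alpha$ is \emph{$\delta$-invisible} in an interval of digits $I=[\mu,\lambda)\cap\Z$ if
\[
\operatorname{dist}(\alpha,B^\lambda\Z)\leq B^\mu N^{-\delta}.
\]
It is then $\delta$-invisible in every subinterval of $I$. An integer combination of such numbers, with coefficients of total modulus at most $N^{\delta-\delta'}$, is $\delta'$-invisible in $I$. We allow empty intervals, and they impose no condition.

Let $h^*$ be uniform on $[H]$ and independent of $r$. A real polynomial $g$ of degree at most $d$, depending only on $r$, is \emph{generic} if $g(h^*)$ is $\eta$-equidistributed.

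\begin{definition}\label{frame}
A frame of type $(k_1,\dots,k_V)$ and quality $\delta$ consists of a non-random partition of $\{0,\dots,J-1\}$ into intervals $I_1,\dots,I_V$, a random integer $h$ and a random vector $\mathbf D\in\Z^V$, jointly distributed with $r$, such that the following hold.
\begin{itemize}
\item[(a)] Let $\mathbf y\in\Z^V$ with $|\mathbf y|_\infty\leq N^\delta$. Then $|h+\mathbf D\cdot\mathbf y|\leq2H$. Conditionally on any value of $r$, the law of $h+\mathbf D\cdot\mathbf y$ is within $N^{-\delta}$ of the uniform law on $[H]$.
\item[(b)] For all $i$ and $v$, consider $p_i(h+\mathbf D\cdot\mathbf y)$ as a polynomial in $\mathbf y$. If a monomial has total degree at least $2$ and degree greater than $k_v$ in $y_v$, then its coefficient is $\delta$-invisible in $I_v$.
\item[(c)] For every generic $g$ and every $v$, the variable $g(h)D_v$ is $\delta$-equidistributed.
\end{itemize}
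\end{definition}

\begin{proposition}\label{separation}
There are $V\in\N$ and $0<\delta<\eta$, depending only on $d,L,c,\eta$, such that a frame of type $(0,\dots,0)\in\Z^V$ and quality $\delta$ exists whenever $N$ is large and $B\leq N^\delta$.
\end{proposition}

\subsection{The induction}

The next lemma trades one variable for many variables of lower degree.

\begin{lemma}\label{inductive}
For all $V\in\N$ and $0<\delta<\eta$ there are $K\in\N$ and $0<\delta'<\delta$ with the following property. Suppose that $N$ is large, that $B\leq N^{\delta'}$, and that there is a frame of quality $\delta$ and type $(k_1,\dots,k_{V-1},k)$, where $1\leq k\leq d$. Then there is a frame of quality $\delta'$ and type
\[
(k_1,\dots,k_{V-1},\underbrace{k-1,\dots,k-1}_{K}).
\]
\end{lemma}

\begin{proof}[Proof that Lemma \ref{inductive} implies Proposition \ref{separation}]
The choice $V=1$, $h=h^*$, $D_1=1$ is a frame of type $(d)$ and quality $\eta/3$. Apply the lemma repeatedly, each time to a largest entry of the type. Each application lowers by one the number of entries equal to that largest value, and creates only smaller entries. So we reach the zero type after finitely many steps. The types and qualities that occur depend only on $d,L,c,\eta$.
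\end{proof}

\begin{proof}[Proof of Lemma \ref{inductive}]
Consider the monomials of total degree between $2$ and $d$ that have degree exactly $k$ in $y_V$. List their coefficients in all the polynomials $p_i(h+\mathbf D\cdot\mathbf y)$ as $\alpha_1,\dots,\alpha_R$, and let $e_1,\dots,e_R\geq2$ be the corresponding total degrees. After padding the list with zeros, we may take $R=(L+1)(d+1)^V$. Let $A=A(R,d)$ and $C=C_{d+1}$ be the constants of Lemmas \ref{recurrence} and \ref{weyl}. Put
\[
T=\floor{N^{\delta/(10d)}},\qquad Q_*=\lceil N^{3A\e}\rceil,\qquad M=\lceil Q_*^dN^{3\e}\rceil,\qquad X=\floor{N^{\e/d}},
\]
where $0<\e<\delta$ is fixed and so small that
\begin{equation}\label{small}
M^{R+1}X\leq T^{1/(20C)}
\end{equation}
for large $N$. Finally, put $K=\lceil2c/\e\rceil$ and $\delta'=\e/(4d)$. Note that $R$ is determined before $\e$, and $K$ after it.

\smallskip
\emph{Construction.} Since $B\leq N^\e$, we can split $I_V$ into $K$ intervals $I_l'=[\mu_l,\lambda_l)\cap\Z$ with $B^{\lambda_l-\mu_l}\leq N^\e$. Choose
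\[
t\in[T]\qquad\text{and}\qquad\mathbf x\in[X]^{V-1}\times[Q_*X]
\]
uniformly, and independently of each other and of $(r,h,\mathbf D)$.

Next we round each of the numbers $\alpha_\rho t^{e_\rho}B^{-\lambda_l}\bmod1$ at random to a neighboring multiple $\zeta_{l,\rho}$ of $1/M$. Precisely, let $\Lambda(x)=\max(0,1-M\norm x)$. Given all previous choices, the $\zeta_{l,\rho}$ are independent, and $\zeta_{l,\rho}$ takes the value $\zeta\in M^{-1}\Z/\Z$ with probability $\Lambda(\alpha_\rho t^{e_\rho}B^{-\lambda_l}-\zeta)$.

Let $Q_l$ be the least positive integer such that $\norm{Q_l^k\zeta_{l,\rho}}\leq N^{-3\e}$ for all $\rho$. Lemma \ref{recurrence} gives $Q_l\leq Q_*$. As $Q_*^d/M\leq N^{-3\e}$, we obtain
\begin{equation}\label{killed}
\operatorname{dist}(Q_l^k\alpha_\rho t^{e_\rho},B^{\lambda_l}\Z)\leq2N^{-3\e}B^{\lambda_l}\leq2N^{-2\e}B^{\mu_l}.
\end{equation}
The new frame has the intervals $I_1,\dots,I_{V-1},I_1',\dots,I_K'$ and the data
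\[
h'=h+t\mathbf D\cdot\mathbf x,\qquad\mathbf D'=(tD_1,\dots,tD_{V-1},tQ_1D_V,\dots,tQ_KD_V).
\]
We denote its variables by $\mathbf y'=(y_1,\dots,y_{V-1},z_1,\dots,z_K)$. Then
\begin{equation}\label{substitution}
h'+\mathbf D'\cdot\mathbf y'=h+t\mathbf D\cdot(\mathbf x+\mathbf w),\qquad\text{where }\mathbf w=\Big(y_1,\dots,y_{V-1},\sum_lQ_lz_l\Big).
\end{equation}

\smallskip
\emph{Property} (a). Let $|\mathbf y'|_\infty\leq N^{\delta'}$. The coordinates of $t(\mathbf x+\mathbf w)$ are $O(TQ_*X)$, hence at most $N^\delta$. This gives the bound $2H$.

The vector $\mathbf x$ is independent of $(r,h,\mathbf D,t,Q_1,\dots,Q_K)$. Conditionally on these, the laws of $\mathbf x+\mathbf w$ and $\mathbf x$ differ by $O(N^{\delta'}/X)=O(N^{-3\delta'})$. So, given $r$, the law of \eqref{substitution} is within $O(N^{-3\delta'})$ of the law of $h+\mathbf D\cdot t\mathbf x$. The latter is within $N^{-\delta}$ of uniform, because $t\mathbf x$ is independent of $(r,h,\mathbf D)$ and the old frame satisfies (a).

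\smallskip
\emph{Property} (b). By \eqref{substitution}, the new polynomials are obtained from the old ones by substituting $t(\mathbf x+\mathbf w)$ for $\mathbf y$. This turns a monomial into a polynomial with integer coefficients of size $O((TQ_*X)^d)=O(N^{\delta/5})$. It raises neither the total degree nor the degree in $y_v$ for $v<V$. The degree in each $z_l$ is at most the old degree in $y_V$. For the variables $y_v$ with $v<V$, property (b) is therefore inherited from the old frame.

Now take a new monomial of total degree at least $2$ and of degree at least $k$ in $z_l$. Its coefficient receives contributions from two kinds of old monomials, both of total degree at least $2$. Those of degree greater than $k$ in $y_V$ have coefficients that are $\delta$-invisible in $I_l'$. Their total contribution is within $O(N^{-4\delta/5}B^{\mu_l})$ of $B^{\lambda_l}\Z$.

The other kind has the form $\alpha_\rho y_V^k\prod_{v<V}y_v^{n_v}$. After the substitution, its part of degree at least $k$ in $z_l$ is exactly
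\[
Q_l^k\alpha_\rho t^{e_\rho}\,z_l^k\prod_{v<V}(x_v+y_v)^{n_v}.
\]
The large coordinate $x_V$ does not appear here. The product has integer coefficients of size $O(X^d)=O(N^\e)$. By \eqref{killed}, the contribution is within $O(N^{-\e}B^{\mu_l})$ of $B^{\lambda_l}\Z$. Hence the new coefficient is $\delta'$-invisible in $I_l'$.

\smallskip
\emph{Property} (c). Let $g$ be generic, let $l\in[K]$ and let $1\leq n\leq N^{\delta'}$. We bound $\E\,e(ng(h')tQ_lD_V)$. Put $\beta=g(h)D_V$, and call $\beta$ bad if $\norm{u\beta}\leq T^{-3/4}$ for some integer $1\leq u\leq T^{1/3}$. For each $u$ this condition defines $u$ arcs of total length $2T^{-3/4}$. The old property (c) and \eqref{ET} give
\[
\mathbb P(\beta\text{ is bad})\ll T^{1/3}\big(T^{-3/4}+T^{1/3}N^{-\delta}\log N\big)\ll T^{-1/3}.
\]
Fix $r,h,\mathbf D,\mathbf x$ such that $\beta$ is not bad. If $Q\in[Q_*]$ and $\psi$ is any polynomial of degree at most $d+1$ with linear coefficient $nQ\beta$, then
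\begin{equation}\label{linearcoefficient}
|\E_{t\in[T]}e(\psi(t))|\leq T^{-1/(4C)}.
\end{equation}
Otherwise Lemma \ref{weyl} would give $u\leq T^{1/4}$ with $\norm{unQ\beta}\leq T^{-3/4}$, and $unQ\leq T^{1/3}$ by \eqref{small}.

The integer $Q_l$ is a function $Q(\boldsymbol\zeta)$ of $\boldsymbol\zeta=(\zeta_{l,\rho})_\rho$. So the conditional expectation that we have to bound is
\[
\sum_{\boldsymbol\zeta\in(M^{-1}\Z/\Z)^R}\ \underset{t\in[T]}\E\ e\big(nQ(\boldsymbol\zeta)D_V\,t\,g(h+t\mathbf D\cdot\mathbf x)\big)\prod_{\rho=1}^R\Lambda(\alpha_\rho t^{e_\rho}B^{-\lambda_l}-\zeta_\rho).
\]
The Fourier coefficients of $\Lambda$ are non-negative and sum to $\Lambda(0)=1$. Expand each factor $\Lambda$ in its Fourier series. Since every $e_\rho$ is at least $2$, each resulting phase still has linear coefficient $nQ(\boldsymbol\zeta)\beta$. By \eqref{linearcoefficient} and \eqref{small}, the sum has modulus at most
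\[
M^RT^{-1/(4C)}\leq T^{-1/(5C)}\leq X^{-4}.
\]
Adding the probability that $\beta$ is bad, we get a bound of at most $N^{-\delta'}$. For the variables $g(h')tD_v$ with $v<V$, the same argument applies with $\beta=g(h)D_v$, with $Q=1$ and without the factors $\Lambda$.
\end{proof}

\section{Proof of Proposition \ref{digits}}\label{final}

If $a$ has type (P), we replace it by $a+1/2$, which does not change $S$. Put $d=\lceil c\rceil+1$ and $c_0=\frac12\min(1,c-1)$. We choose the other parameters in the following order.
\begin{itemize}
\item Take $0<\eta<1/(10(d+1))$ small enough for Lemma \ref{equidistribution}, and let $H=\floor{N^\eta}$.
\item Let $V,\delta$ be given by Proposition \ref{separation}, and let $Y=\floor{N^{\delta/(4d)}}$.
\item Put $\omega=\delta/(100d)$. Then $B^{20}\leq Y$, $B^J\leq N^c$ and $J=O(1)$.
\item Let $\Delta=N^\sigma$, where $\sigma>0$ is sufficiently small in terms of all the above and of the exponents in \eqref{uniform}. In particular, $\Delta^2<B$.
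\end{itemize}
Let $j_0$ be the least integer with $B^{j_0+1}\geq N^{c-1-c_0}$, so that $0\leq j_0<J$. We shall eliminate every digit except the $j_0$-th.

\subsection{Step 1: Smoothing the digits}

Let $F_{i,j}$ be the function on $\T$ obtained by averaging $x\mapsto\phi_{i,j}(\floor{Bx})$ over all translations of size at most $1/(B\Delta)$. It is $1$-bounded and $B\Delta$-Lipschitz. By \eqref{step} and the triangle inequality,
\begin{equation}\label{smoothuniform}
\norm{F_{i_0,j}}_{U^k(\T)}\ll_kB^{-\eta_k}.
\end{equation}
We have $F_{i,j}(x/B^{j+1})=\phi_{i,j}(\floor{x/B^j})$ unless $\norm{x/B^j}\leq1/\Delta$. By Lemma \ref{equidistribution} ii), we can replace each factor $\phi_{i,j}(\floor{a(n+i)/B^j})$ in $S$ by $F_{i,j}(a(n+i)/B^{j+1})$, at a total cost of $O(1/\Delta)$.

\subsection{Step 2: Double averaging and Taylor expansion}

Write $n=r+h$, with $r$ uniform on the integers of $(N,2N]$ and $h$ uniform on $[H]$. This changes $S$ by $O(H/N)$. Let $p$ be the Taylor polynomial of degree $d$ of $x\mapsto a(r+x)$ at $0$, and put $p_i(x)=p(x+i)$. For $|x|\leq3H$ we have
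\begin{equation}\label{taylor}
|a(r+x)-p(x)|+|a'(r+x)-p'(x)|\leq N^{-1},\qquad|p''(x)|\leq N^{c-2+o(1)}.
\end{equation}
On $[N,3N]$, the function $\floor{a/B^J}$ is monotone and takes at most $N^{1/2+o(1)}$ values. It is therefore constant on $[r,r+2H]$, except with probability $O(N^{-1/4})$. When it is constant, the factors $\Phi_i$ do not depend on $h$. Hence
\begin{equation}\label{double}
|S|\leq\E_r\big|\E_{h\in[H]}W_r(h)\big|+O(1/\Delta),\qquad W_r(h)=\prod_{i=0}^L\prod_{j=0}^{J-1}F_{i,j}\big(p_i(h)/B^{j+1}\big).
\end{equation}

The digit $j_0$ sees only the linear part of $p$. Indeed,
\begin{equation}\label{flat}
H^2N^{c-2+o(1)}B^{-j_0-1}\leq N^{2\eta-1/2+o(1)}\leq N^{-1/4}.
\end{equation}
Put $\theta=a'(r)/B^{j_0+1}$ and $G_\theta(x)=\prod_{i=0}^LF_{i,j_0}(x+i\theta)$. Then, for $|h|\leq2H$,
\begin{equation}\label{survivor}
\prod_{i=0}^LF_{i,j_0}\big(p_i(h)/B^{j_0+1}\big)=G_\theta\big(a(r)/B^{j_0+1}+h\theta\big)+O(1/\Delta).
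\end{equation}

\subsection{Step 3: Changing variables}

Let $h,\mathbf D,I_1,\dots,I_V$ be the frame that Proposition \ref{separation} gives for $p_0,\dots,p_L$. By \eqref{double} and property (a),
\begin{equation}\label{afterframe}
|S|\leq\E_{r,h,\mathbf D}\Big|\underset{\mathbf y\in[Y^2]^V}\E W_r(h+\mathbf D\cdot\mathbf y)\Big|+O(1/\Delta).
\end{equation}
Let $\iota$ range over the pairs $(i,j)$ with $0\leq i\leq L$, $0\leq j<J$ and $j\neq j_0$. There are $k=(L+1)(J-1)$ of them, and $2\leq k=O(1)$. For $\iota=(i,j)$, let $v=v(\iota)$ be the index with $j\in I_v$, and put
\[
\theta_\iota=\theta D_v,\qquad\theta_\iota'=p_i'(h)D_v/B^{j+1}.
\]
Let $\mathbf y$ be an integer vector with $|\mathbf y|_\infty\ll Y^2$, and let $s$ be an integer with $|s|\leq Y$. Monomials of degree at most $d$ have size $O(N^{\delta/2})$ at such vectors. By property (b), every nonlinear monomial of $p_i(h+\mathbf D\cdot\mathbf y)$ that involves $y_v$ has a coefficient within $B^jN^{-\delta}$ of $B^{j+1}\Z$. Therefore
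\begin{equation}\label{linear}
\frac{p_i(h+\mathbf D\cdot\mathbf y+sD_v)}{B^{j+1}}\equiv\frac{p_i(h+\mathbf D\cdot\mathbf y)}{B^{j+1}}+s\theta_\iota'+O(N^{-\delta/2})\pmod1.
\end{equation}

\subsection{Step 4: Counting linear relations}

Put $\kappa=1/(B\Delta^2)$. Let $Z_\iota$ be the number of integer pairs $(b,b')$ with
\begin{equation}\label{relation}
0<|b|\leq1/\kappa,\qquad|b'|\leq1/\kappa,\qquad\norm{b\theta_\iota+b'\theta_\iota'}\leq1/Y.
\end{equation}

\begin{lemma}\label{fewrelations}
Except with probability $O(1/B)$, we have $Z_\iota\leq2\Delta^2$ for every $\iota$.
\end{lemma}

\begin{proof}
Fix $\iota=(i,j)$ and put $\gamma=bB^{-j_0-1}+b'B^{-j-1}$. Since $1/\kappa<B^2$, we can have $\gamma=0$ only if $|j-j_0|=1$, and then for at most $2\Delta^2$ pairs $(b,b')$.

Suppose that $\gamma\neq0$. Property (a) implies $|h|\leq2H$ and $|D_v|\leq4H$. So \eqref{taylor} and \eqref{flat} give $\theta_\iota=p_i'(h)D_v/B^{j_0+1}+O(N^{-1/4})$. Hence \eqref{relation} implies
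\[
\norm{\gamma p_i'(h)D_v}\leq2/Y.
\]
By Lemma \ref{equidistribution} i), the variable $\gamma a'(r)$ is $2\eta$-equidistributed. The law of $r+h^*+i$ is within $O(H/N)$ of that of $r$, and $\gamma p_i'(h^*)=\gamma a'(r+h^*+i)+O(B/N)$. It follows that the polynomial $\gamma p_i'$ is generic. By property (c) and \eqref{ET}, the displayed inequality has probability $O(1/Y)$. Summing over the $O(B^4)$ pairs $(b,b')$ and over $\iota$ proves the lemma.
\end{proof}

Let $S_\iota=\{s\in\Z:|s|\leq Y,\ \norm{s\theta_\iota'}\leq\kappa\}$. By \eqref{linear}, shifting $y_{v(\iota)}$ by an element of $S_\iota$ hardly changes the factor of $W_r$ indexed by $\iota$. The next lemma shows that these shifts still move the digit $j_0$ freely.

\begin{lemma}\label{spread}
For every $x\in\T$ we have $\#\{s\in S_\iota:\norm{s\theta_\iota-x}\leq\kappa\}\ll\kappa(1+Z_\iota)|S_\iota|$.
\end{lemma}

\begin{proof}
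Consider a set of integers $s$ that lie in an interval of length $Y$ and for which $s\theta_\iota'$ lies in an arc of length $\kappa$. Subtracting one of its elements shows that it has at most $|S_\iota|$ elements. In particular, $|S_\iota|\gg\kappa Y$.

Fix a Schwartz function $\varphi\geq0$ such that $\varphi\geq1$ on $[-1,1]$ and $\widehat\varphi$ is supported in $[-1,1]$. Put $\Psi(x)=\sum_{n\in\Z}\varphi((x+n)/\kappa)=\kappa\sum_b\widehat\varphi(\kappa b)e(bx)$. The number to be estimated is at most
\[
\sum_{s\in\Z}\varphi(s/Y)\,\Psi(s\theta_\iota')\,\Psi(s\theta_\iota-x).
\]
Expand the last factor in its Fourier series. The term $b=0$ contributes $O(\kappa|S_\iota|)$, by the first paragraph and the decay of $\varphi$. For $b\neq0$, expand $\Psi(s\theta_\iota')$ too. By Poisson summation, $\sum_s\varphi(s/Y)e(s\xi)$ is $O(Y)$ and vanishes when $\norm\xi>1/Y$. These terms therefore contribute $O(\kappa^2YZ_\iota)=O(\kappa Z_\iota|S_\iota|)$.
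\end{proof}

\subsection{Step 5: Eliminating the other digits}

Fix $r,h,\mathbf D$ outside the exceptional event of Lemma \ref{fewrelations}. Choose $s_\iota\in S_\iota$ and $\xi_\iota\in[-\kappa,\kappa]$ uniformly and independently. For every $\iota$, add $s_\iota$ to the coordinate $y_{v(\iota)}$. This changes the inner average in \eqref{afterframe} by $O(1/Y)$.

Now fix $\mathbf y$ as well. By \eqref{linear} and the Lipschitz bound, deleting $s_\iota$ from the factor indexed by $\iota$ changes that factor by $O(B\Delta(\kappa+N^{-\delta/2}))=O(1/\Delta)$. Using also \eqref{survivor}, we obtain
\[
W_r\Big(h+\mathbf D\cdot\mathbf y+\sum_\iota s_\iota D_{v(\iota)}\Big)=G_\theta\Big(x+\sum_\iota z_\iota\Big)\prod_\iota b_\iota+O(1/\Delta),\qquad z_\iota=s_\iota\theta_\iota+\xi_\iota.
\]
Here $x$ depends only on $r,h,\mathbf D,\mathbf y$, and $b_\iota$ is $1$-bounded and does not depend on $(s_\iota,\xi_\iota)$. Apply \eqref{box} to the independent variables $(s_\iota,\xi_\iota)$. The expectation of the main term has modulus at most the $2^k$-th root of
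\begin{equation}\label{cube}
\E\prod_{\underline\e\in\{0,1\}^k}\mathcal C^{|\underline\e|}G_\theta\Big(x+\sum_\iota z_\iota^{\e_\iota}\Big).
\end{equation}

By Lemma \ref{spread}, each $z_\iota$ has a density on $\T$ that is $O(\Delta^2)$. Fix the variables $z_\iota^1$, and write the expectation over the $z_\iota^0$ as an integral over $\T^k$. Every factor with $\underline\e\neq\underline0$ omits at least one variable of integration, and so does each of the $k$ densities. A second application of \eqref{box}, now with Haar measure, bounds \eqref{cube} by $O(\Delta^{2k}\norm{G_\theta}_{U^k(\T)})$. Returning to \eqref{afterframe}, we conclude that
\begin{equation}\label{almost}
|S|\ll\frac1\Delta+\E_r\Big(\Delta^{2k}\norm{G_\theta}_{U^k(\T)}\Big)^{2^{-k}}.
\end{equation}

\subsection{Finishing the proof}

It remains to average over the base point. The function $\theta\mapsto\norm{G_\theta}_{U^k(\T)}^{2^k}$ is $O(B\Delta)$-Lipschitz on $\T$. By Lemma \ref{equidistribution} i), with $b=1$ and $b'=0$, the variable $\theta$ is $2\eta$-equidistributed. Koksma's inequality, \eqref{ET}, \eqref{vN} and \eqref{smoothuniform} give
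\[
\E_r\norm{G_\theta}_{U^k(\T)}^{2^k}\leq\norm{F_{i_0,j_0}}_{U^{k+L+1}(\T)}^{2^k}+O(B\Delta N^{-2\eta}\log N)\ll B^{-\eta'}
\]
for some $\eta'>0$. By H\"older's inequality, \eqref{almost} becomes
\[
|S|\ll\Delta^{-1}+\Delta B^{-\eta'4^{-k}}.
\]
Neither $k$ nor $\eta'$ depends on $\sigma$. So $S\ll N^{-\sigma}$ when $\sigma$ is small enough. \qed

\appendix
\section{Some properties of admissible functions}

\subsection{Hardy field functions}

\begin{lemma}\label{hardy}
Let $a$ be a positive function in a Hardy field. Suppose that $a(t)/t^D\to\infty$ and $a(t)/t^{D+1}\to0$ for some integer $D$, and that $a(t)\gg t^{1+\e}$ for some $\e>0$. Then $a$ satisfies the estimates in {\rm(R)}.
\end{lemma}

\begin{proof}
We may assume that the field contains $t$ and $\log t$. The limit $c=\lim\log a(t)/\log t$ exists and exceeds $1$. Suppose that $g=a^{(k)}$ satisfies $|g|=t^{c-k+o(1)}$. By L'Hospital's rule, $|g|$ tends to $0$ or to $\infty$, and $tg'/g\to c-k$. If $c\neq k$, this gives $|g'|=t^{c-k-1+o(1)}$. If $c=k$, we use in addition that $\log|g|$ is unbounded. This forces $|g'/g|\geq1/(t\log^2t)$ for large $t$, and the same conclusion follows.
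\end{proof}

\subsection{Equidistribution estimates}

We keep the definitions of $c_0$, $j_0$ and $J$ from Sections \ref{reduction} and \ref{final}. In case (P) we again replace $a$ by $a+1/2$.

\begin{lemma}\label{equidistribution}
Let $r$ be uniform on the integers of $(N,2N]$. Let $\eta>0$ be sufficiently small in terms of $a$, and let $N^\omega/q<B\leq N^\omega$ for a fixed $0<\omega\leq\eta$. The following hold for $0\leq j<J$ and large $N$.

i) Let $b,b'$ be integers with $0<|b|\leq B^2$ and $|b'|\leq B^2$. If $\gamma=bB^{-j_0-1}+b'B^{-j-1}$ is non-zero, then $\gamma a'(r)$ is $2\eta$-equidistributed.

ii) If $\sigma>0$ is small in terms of $a$ and $\omega$, then $\mathbb P(\norm{a(r)/B^j}\leq N^{-\sigma})\ll N^{-\sigma}$.
\end{lemma}

\begin{proof}
In i), if $j\leq j_0+2$, then $\gamma$ is a non-zero multiple of $B^{-j_0-3}$. For larger $j$, the first term of $\gamma$ dominates. In both cases,
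\begin{equation}\label{gammasize}
N^{1-c+c_0-3\eta}\leq B^{-j_0-3}\leq|\gamma|\leq2B.
\end{equation}

\emph{Type} (R). We claim that for each $0<\e\leq1$ there is $\e'>0$ such that
\begin{equation}\label{expsum}
\E\,e(\gamma a^{(\nu)}(r))\ll N^{-\e'}\qquad\text{for }\nu\in\{0,1\}\text{ and all real }\gamma\text{ with }N^{\nu-c+\e}\leq|\gamma|\leq N.
\end{equation}
Part i) follows from this and \eqref{gammasize}. Part ii) follows from this and \eqref{ET}, since $B^j<N^{c-1/2}$.

To prove the claim, put $g=\gamma a^{(\nu)}$ and write $|\gamma|N^{c-\nu}=N^\tau$, so that $\e\leq\tau\leq c+1$. On $[N,3N]$ we have $|g^{(k)}|=N^{\tau-k+o(1)}$ for each $k$, uniformly in $\gamma$. Take $k=\lceil c\rceil+2$ and $T=\floor{N^{1-\e/(2k)}}$. On $[r,r+T]$, the function $g$ is within $1/N$ of a Taylor polynomial whose degree is at least $k$ and depends only on $c$ and $\e$. The $k$-th coefficient $\beta$ of this polynomial satisfies
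\[
N^{\e/3}T^{-k}\leq|\beta|\leq N^{-1/2}.
\]
By Lemma \ref{weyl}, the average of $e(g(r+t))$ over $t\in[T]$ is $O(N^{-\e'})$ when $\e'$ is small. Averaging over $r$ proves \eqref{expsum}.

\emph{Type} (P). Here $c_0=1/2$, and the leading coefficient of $a$ is rational. If i) fails, Lemma \ref{weyl} applied to the leading coefficient gives a positive integer $u\leq N^{O(\eta)}$ with
\begin{equation}\label{major}
\norm{u\gamma}\leq N^{1-c+O(\eta)}.
\end{equation}
Recall that $B^{j_0+1}\geq N^{1/2}$. If $B^{j+1}\geq N^{1/4}$, then $|u\gamma|<1/2$, and so $\norm{u\gamma}\geq|\gamma|$. If $B^{j+1}<N^{1/4}$, then $0<|ubB^{j-j_0}|<1/2$, and so
\[
B^{j+1}\norm{u\gamma}\geq\norm{ubB^{j-j_0}}\geq B^{j-j_0}.
\]
In both cases $\norm{u\gamma}\geq B^{-j_0-3}\geq N^{3/2-c-3\eta}$, which contradicts \eqref{major} when $\eta$ is small.

Part ii) is trivial for $j=0$, because $\norm{a(r)}=1/2$. Let $j\geq1$ and $1\leq n\leq N^{2\sigma}$. The leading coefficient $\beta$ of $na/B^j$ satisfies $N^{1/2-c}\ll|\beta|\ll N^{2\sigma-\omega}$. For small $\sigma$, Lemma \ref{weyl} shows that $a(r)/B^j$ is $2\sigma$-equidistributed, and \eqref{ET} completes the proof.
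\end{proof}

\begin{thebibliography}{99}

\bibitem{ADM} B. Adamczewski, M. Drmota, C. M\"ullner. (Logarithmic) densities for automatic sequences along primes and squares. \emph{Trans. Amer. Math. Soc.} 375 (2022).

\bibitem{Ber} V. Bergelson. Weakly mixing PET. \emph{Ergodic Theory Dynam. Systems} 7 (1987).

\bibitem{BKM} J. Byszewski, J. Konieczny, C. M\"ullner. Gowers norms for automatic sequences. \emph{Discrete Anal.} (2023), Paper No. 4.

\bibitem{Cob} A. Cobham. Uniform tag sequences. \emph{Math. Systems Theory} 6 (1972).

\bibitem{DT} C. Dartyge, G. Tenenbaum. Congruences de sommes de chiffres de valeurs polynomiales. \emph{Bull. London Math. Soc.} 38 (2006).

\bibitem{DDM} J.-M. Deshouillers, M. Drmota, J. F. Morgenbesser. Subsequences of automatic sequences indexed by $\floor{n^c}$ and correlations. \emph{J. Number Theory} 132 (2012).

\bibitem{DDMSS} J.-M. Deshouillers, M. Drmota, C. M\"ullner, A. Shubin, L. Spiegelhofer. Synchronizing automatic sequences along Piatetski-Shapiro sequences. arXiv:2211.01422.

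\bibitem{DMR11} M. Drmota, C. Mauduit, J. Rivat. The sum-of-digits function of polynomial sequences. \emph{J. Lond. Math. Soc.} 84 (2011).

\bibitem{DMR19} M. Drmota, C. Mauduit, J. Rivat. Normality along squares. \emph{J. Eur. Math. Soc.} 21 (2019).

\bibitem{Fra} N. Frantzikinakis. Multiple recurrence and convergence for Hardy sequences of polynomial growth. \emph{J. Anal. Math.} 112 (2010).

\bibitem{Gelfond} A. O. Gelfond. Sur les nombres qui ont des propri\'et\'es additives et multiplicatives donn\'ees. \emph{Acta Arith.} 13 (1968).

\bibitem{GT} B. Green, T. Tao. The quantitative behaviour of polynomial orbits on nilmanifolds. \emph{Ann. of Math.} 175 (2012).

\bibitem{Kon} J. Konieczny. Gowers norms for the Thue--Morse and Rudin--Shapiro sequences. \emph{Ann. Inst. Fourier} 69 (2019).

\bibitem{MR05} C. Mauduit, J. Rivat. Propri\'et\'es $q$-multiplicatives de la suite $\floor{n^c}$, $c>1$. \emph{Acta Arith.} 118 (2005).

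\bibitem{MR09} C. Mauduit, J. Rivat. La somme des chiffres des carr\'es. \emph{Acta Math.} 203 (2009).

\bibitem{Morg} J. F. Morgenbesser. The sum of digits of $\floor{n^c}$. \emph{Acta Arith.} 148 (2011).

\bibitem{MS} C. M\"ullner, L. Spiegelhofer. Normality of the Thue--Morse sequence along Piatetski-Shapiro sequences, II. \emph{Israel J. Math.} 220 (2017).

\bibitem{Slevel} L. Spiegelhofer. The level of distribution of the Thue--Morse sequence. \emph{Compos. Math.} 156 (2020).

\bibitem{Scubes} L. Spiegelhofer. Thue--Morse along the sequence of cubes. arXiv:2308.09498.

\bibitem{Tao} T. Tao. \emph{Higher order Fourier analysis}. Graduate Studies in Mathematics 142, Amer. Math. Soc., 2012.

\bibitem{Tsinas} K. Tsinas. Joint ergodicity of Hardy field sequences. \emph{Trans. Amer. Math. Soc.} 376 (2023).

\end{thebibliography}

\end{document}
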